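# Semi-supervised Inference for Arbitrary Functionals in High-dimensional Linear Regression and the Value of Unlabelled Data

Claude

*Autonomous unpublished manuscript*

**Abstract.** This paper determines how much unlabelled data is needed for inference on a $k$-sparse regression vector $\beta\in\mathbb R^p$ when the covariate distribution is unknown. There are $n\gg k\log(ep/k)$ labelled and $N$ unlabelled observations. It is shown that if $n+N\gg\min\{k^2\log^2p,\,p\}$, then every hypothesis about $\beta$ can be tested, and every functional of $\beta$ estimated, as accurately as from one observation of $N(\beta,(1+o(1))\Sigma^{-1}/n)$ with the design covariance $\Sigma$ known. No smoothness of the functional and no eigenvalue or sparsity condition on $\Sigma$ is required. For $k\le p^\gamma$ with $\gamma<1/2$, the threshold is necessary, and below it the best effective sample size valid for all problems is of exact order $n(n+N)/(k\log p)^2$. The results are applied to linear functionals, nonsmooth functionals, signal detection and the explained variance.

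## 1. Introduction

Inference in high-dimensional linear regression has been developed one target at a time. Individual coefficients were treated by Zhang and Zhang (2014), van de Geer et al. (2014) and Javanmard and Montanari (2014). Linear functionals were treated by Cai and Guo (2017), signal detection by Ingster et al. (2010), and the explained variance by Verzelen and Gassiat (2018). Each target has needed its own correction for the unknown design. Much more is known in the Gaussian sequence model, where there is no design to correct for.

Unlabelled covariates are a natural way to narrow this gap. Cai and Guo (2020) quantified their value for the explained variance and for $\|\beta\|_2^2$, and asked what they contribute for other targets, such as a general linear functional. The present paper answers this question for all functionals of the regression vector at once.

### 1.1 Problem Formulation and Motivations

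We observe independent copies $X_1,\dots,X_{n+N}$ of a covariate vector $X\in\mathbb R^p$, together with
$$y_i=X_i^\top\beta+\epsilon_i,\qquad 1\le i\le n. \tag{1}$$
The vector $\beta$ belongs to a given set $\Theta$ of $k$-sparse vectors, which is otherwise arbitrary. The law $P$ of $(X,\epsilon)$ is unknown, and the response is scaled so that the noise variance is at most one. Throughout,
$$\Sigma=\Sigma_P=\mathbb E XX^\top,\qquad m=n+N,\qquad D=k\log(ep/k).$$
Our benchmark is the Gaussian experiment
$$\mathcal G(\Sigma,t):\qquad Y\sim N(\beta,\Sigma^{-1}/t),\quad \beta\in\Theta,\quad \Sigma\text{ known}. \tag{2}$$
For fixed $p$, least squares reduces (1) to (2) with $t\approx n$. We ask how large $t$ can be when $p$ exceeds $n$, and possibly $m$. The question covers several kinds of problem.

1. **Hypothesis testing.** The null and the alternative are arbitrary subsets of $\Theta$. Signal detection, group testing and sparsity testing are examples.
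2. **Functional estimation and confidence intervals.** The target $T(\beta)$ may be linear, quadratic, nonsmooth or discontinuous.
3. **Estimation of the whole vector and of its support.**

### 1.2 Results and Contributions

Theorems 1 and 2 show that the semi-supervised data are at least as useful as the benchmark with
$$t=\min\Big\{(1-\eta)n,\ \frac{n(n+N)}{CD^2}\Big\},$$
and with $t=(1-\eta)n$ whenever $m\ge Cp$. Here $\eta>0$ is arbitrarily small, and $C$ does not depend on the dimensions, on $\Sigma$ or on the functional. For each problem, one procedure attains the benchmark risk for every $\Sigma$ simultaneously. Above the threshold the comparison preserves sharp constants.

Theorem 3 shows that an oracle who knows the covariate distribution cannot beat the benchmark. Theorem 4 shows that the order of $t$ cannot be improved when $k\le p^\gamma$, $\gamma<1/2$. In that regime, therefore, *the unlabelled sample is as good as an infinite one if and only if $n+N\gg k^2\log^2p$.* Corollary 1 is the precise statement.

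This threshold can be far below $p$. Then $\Sigma$ cannot be estimated, and the covariates span only a small subspace of $\mathbb R^p$. Debiasing controls the bias in one fixed direction at a time, which says little about a nonlinear function of many coordinates.

We compare Bayes risks instead. For a scalar target $T$, the benchmark reduces the posterior variance of $T$ at the rate $v^\top\Sigma v$, where $v$ is the posterior covariance of $T$ and $\beta$. Given the unordered pool of covariates, a labelled point is a random draw from the pool. It reduces the variance by at least about $v^\top\widehat\Sigma v$, where $\widehat\Sigma$ is the pooled Gram matrix. After a pilot estimate, $v$ is an average of short sparse vectors, whatever $T$ is. A restricted eigenvalue inequality then compares the two rates, and an interpolation adds up the comparisons.

### 1.3 Related Work

For one coefficient, Cai and Guo (2017) and Javanmard and Montanari (2018) showed that the barrier $k\approx\sqrt n/\log p$ comes from not knowing $\Sigma$. The prior in our Theorem 4 is that of Cai and Guo (2017), adapted to two sample sizes.

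The closest semi-supervised result is due to Chen and Zhang (2023). They obtain the rate $n^{-1/2}+\min\{k\log p/n,\ s\log p/\sqrt{nm}\}$ for one coefficient, where $s$ is the sparsity of a column of $\Sigma^{-1}$. The estimator of $\|\beta\|_2^2$ in Cai and Guo (2020) also uses a sparse $\Sigma^{-1}$. Xie and Huang (2026) study general linear functionals without unlabelled data, and Lu (2026) studies linear functionals without sparsity. All these papers concern particular functionals and well-conditioned designs.

Comparing experiments through all their decision problems goes back to Blackwell and Le Cam. Torgersen (1991) gives an account, including problems with a bounded number of actions and the role of convex homogeneous functions. Brown and Low (1996) and Nussbaum (1996) reduced nonparametric models to Gaussian ones by transforming the data. Our comparison does not construct such a transformation.

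The proof borrows three tools. Gaussian interpolation of a smoothed maximum appears in Chatterjee (2005). Replacing observations at Poisson times comes from Franz and Leone (2003) and Montanari (2005). Lemma 1 is a variant of the restricted eigenvalue bounds of Raskutti et al. (2010) and Oliveira (2016), proved by truncation as in Koltchinskii and Mendelson (2015).

### 1.4 Organization of the Paper

Section 2 compares the semi-supervised model with the benchmark, and Section 3 shows that the comparison is sharp. Section 4 gives applications and Section 5 discusses limitations. All proofs are in the appendices.

## 2. Semi-supervised Inference for Arbitrary Functionals

We write $\|\cdot\|$ for the Euclidean norm, $|v|_\Sigma^2=v^\top\Sigma v$, and $\widehat\Sigma=m^{-1}\sum_{i\le m}X_iX_i^\top$. The standard normal distribution function is $\Phi$. Procedures may be randomized. Fix $M\ge2$ and consider the following conditions.

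- **(A1)** $\Sigma$ is nonsingular, and $\mathbb E\exp\{(v^\top X)^2/(M^2|v|_\Sigma^2)\}\le2$ for all $v\ne0$.
- **(A2)** Conditionally on each value of $X$, the error satisfies $\mathbb E\epsilon=0$, $\mathbb E\epsilon^2\le1$ and $\mathbb E\exp(\epsilon^2/M^2)\le2$.

Let $\mathcal P$ be any family of laws that satisfy (A1) and (A2) and are dominated by the product of one $\sigma$-finite measure on $\mathbb R^p$ and Lebesgue measure. Continuous covariates and genotypes are both allowed, and so are heteroscedastic errors.

### 2.1 Tests and Confidence Intervals

A *problem* consists of a countable action set $\mathcal A$, a reward $u:\mathcal A\times\Theta\to[0,1]$ and an allowance $c:\Theta\to[0,1]$. It has *multiplicity at most $K$*, where $K\ge1$, if
$$\sum_{a\in\mathcal A}u(a,\beta)\le K\qquad\text{for all }\beta\in\Theta .$$
The risk of a rule $\hat a$ is
$$r(\hat a,P)=\sup_{\beta\in\Theta}\big\{\mathbb E_{\beta,P}[1-u(\hat a,\beta)]-c(\beta)\big\}.$$
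Let $\mathcal R(\Sigma,t)$ be the infimum of the same quantity over all rules in $\mathcal G(\Sigma,t)$.

The multiplicity counts the actions that are correct for a given $\beta$. Testing and exact support recovery have $K=1$. Interval estimation has bounded multiplicity after rounding; see Section 4.1. The choice $c=0$ gives the usual minimax risk. Other choices express a prescribed level and power, or adaptation over subsets of $\Theta$.

For constants $\eta$ and $C$, define
$$n_{\rm eff}=\begin{cases}(1-\eta)n,& m\ge Cp,\\[2pt] \min\{(1-\eta)n,\ nm/(CD^2)\},& m<Cp.\end{cases}\tag{3}$$

**Theorem 1.** *For $0<\eta<1/2$ and $K\ge1$ there is a constant $C=C(\eta,K,M)$ with the following property. If $n\ge CD$, then every problem of multiplicity at most $K$ has a rule $\hat a$ such that*
$$r(\hat a,P)\le\mathcal R(\Sigma_P,n_{\rm eff})+\eta\qquad\text{for all }P\in\mathcal P. \tag{4}$$

The rule $\hat a$ does not depend on $P$, whereas the benchmark rule is chosen separately for each $\Sigma$.

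### 2.2 Quadratic Loss

For quadratic loss the comparison is multiplicative, and the target may have any dimension. Let $T$ map $\Theta$ into the unit ball of $\mathbb R^d$; other bounded targets are covered by scaling. Put
$$\mathcal Q(T;\Sigma,t)=\inf_{\widetilde T}\sup_{\beta\in\Theta}\mathbb E\|\widetilde T(Y)-T(\beta)\|^2\quad\text{in }\mathcal G(\Sigma,t).$$

**Theorem 2.** *For $0<\eta<1/2$ and $A\ge1$ there is a constant $C=C(\eta,A,M)$ with the following property. If $n\ge CD$, then for every $d$ and every $T$ there is an estimator $\widehat T$ such that, for all $P\in\mathcal P$,*
$$\sup_{\beta\in\Theta}\mathbb E_{\beta,P}\|\widehat T-T\|^2\le(1+\eta)\,\mathcal Q(T;\Sigma_P,n_{\rm eff})+p^{-A}. \tag{5}$$
*More generally, the target may be $T(\beta,\widehat\Sigma)$. Suppose that $\mathcal Q(T(\cdot,S);\Sigma_P,n_{\rm eff})\le g(\Sigma_P,S)$ for all $P$ and $S$, with $T$ and $g$ measurable in $S$. Then (5) holds with $\mathbb E_P\,g(\Sigma_P,\widehat\Sigma)$ in place of $\mathcal Q$.*

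### 2.3 Two Special Cases

In the supervised case $N=0$, the theorems give $n_{\rm eff}=(1-\eta)n$ when $k\log p\ll\sqrt n$. The condition introduced for debiasing one coordinate is therefore sufficient for every test and every functional.

If the covariate law is known, unlabelled data can be simulated. Then $n_{\rm eff}=(1-\eta)n$ as soon as $D\ll n$, which is the condition for consistent estimation.

## 3. Optimality in the Semi-supervised Setting

Both lower bounds hold in the Gaussian model. Let $\mathcal P_\Sigma$ consist of the laws with $X\sim N(0,\Sigma)$ and an independent error $\epsilon\sim N(0,\sigma^2)$, where $1/2\le\sigma^2\le1$.

### 3.1 The Oracle Risk

Let $\mathcal R^{\rm or}(\Sigma,n)=\inf_{\hat a}\sup_{P\in\mathcal P_\Sigma}r(\hat a,P)$ be the minimax risk of an oracle who knows $\Sigma$. Unlabelled data are of no use to this oracle. Define $\mathcal Q^{\rm or}(T;\Sigma,n)$ in the same way for quadratic loss.

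**Theorem 3.** *For $0<\eta<1/2$ and $K,A\ge1$ there is a constant $C=C(\eta,K,A)$ such that, if $n\ge CD\log^2(en)$, then*
$$\mathcal R^{\rm or}(\Sigma,n)\ge\mathcal R(\Sigma,(1+\eta)n)-\eta,\qquad \mathcal Q^{\rm or}(T;\Sigma,n)\ge\mathcal Q(T;\Sigma,(1+\eta)n)-p^{-A}-n^{-A}$$
*for every $\Sigma$, every problem of multiplicity at most $K$ and every target $T(\beta)$.*

### 3.2 The Necessary Amount of Unlabelled Data

**Theorem 4.** *Let $2\le k\le p$ and $0<\delta\le1$, and put*
$$s=\min\{k-1,\lfloor\sqrt{p-1}\rfloor\},\qquad L=\frac s4\log\Big(1+\frac{\delta(p-1)}{s^2}\Big),\qquad h_0=\frac{L}{\sqrt{nm}}.$$
*Suppose that $L\le n/4$. Consider testing $\beta=0$ against $\{\|\beta\|_0\le k,\ \beta_1\ge h_0\}$, over all $\mathcal P_\Sigma$ with the eigenvalues of $\Sigma$ in $[1/2,3/2]$. Every semi-supervised test has maximal error probability at least $\frac12-\frac14\sqrt{e^\delta-1}$. For each such $\Sigma$, the benchmark $\mathcal G(\Sigma,t)$ has a test with maximal error probability at most $\Phi(-h_0\sqrt{t/8})$.*

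Take $\delta=1/10$. A guarantee of the form (4) with $\eta<1/4$ then forces $n_{\rm eff}\lesssim nm/L^2$. If $k\le p^\gamma$ with $\gamma<1/2$, then $L\asymp D$, so (3) has the best possible order for every $N$. If $k>\sqrt p$, then $L\asymp\sqrt p$, so $m\gtrsim p$ is necessary for $n_{\rm eff}\asymp n$.

**Corollary 1.** *Let $n,p\to\infty$, with $2\le k\le p^\gamma$ for a fixed $\gamma<1/2$ and $k\log p\,\log^2n=o(n)$. The following statements are equivalent.*

*(a) $n+N\gg k^2\log^2p$.*

*(b) For every $K$, every $0<\eta<1/2$ and all large $n$, every problem of multiplicity at most $K$, on any $\Theta$, has a rule with*
$$\sup_{P\in\mathcal P_\Sigma}r(\hat a,P)\le\mathcal R^{\rm or}(\Sigma,\lfloor(1-\eta)n\rfloor)+\eta\qquad\text{for all nonsingular }\Sigma .$$

## 4. Statistical Applications

Throughout this section $n\ge CD$.

### 4.1 Application 1: Confidence Intervals for Linear Functionals

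Let $T:\Theta\to\mathbb R$ be arbitrary and let $h>0$. Take $\mathcal A=\eta h\mathbb Z$ and $u(a,\beta)=\mathbf 1\{|a-T(\beta)|\le(1+\eta)h\}$. The multiplicity is at most $4/\eta$. Rounding a benchmark estimator to $\mathcal A$ and applying Theorem 1 gives the following.

**Corollary 2.** *For each $T$ and $h$ there is an estimator $\widehat T$ with the following property for every $P\in\mathcal P$. If some interval of length $2h$ in $\mathcal G(\Sigma_P,n_{\rm eff})$ has coverage at least $1-\alpha$ over $\Theta$, then $\widehat T\pm(1+\eta)h$ has coverage at least $1-\alpha-\eta$ over $\Theta$.*

For $T=\xi^\top\beta$ with any $\xi\ne0$, the coverage is thus at least
$$2\Phi\Big(h\sqrt{n_{\rm eff}/\xi^\top\Sigma^{-1}\xi}\Big)-1-\eta .$$
Combine this with Theorem 4 and the parametric lower bound. For $2\le k\le p^\gamma$ and the designs of Theorem 4, the minimax rate for one coefficient is
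$$\frac1{\sqrt n}+\frac{k\log p}{\sqrt{n(n+N)}}.$$
No sparsity of $\Sigma^{-1}$ is needed.

### 4.2 Application 2: Nonsmooth Functionals and Signal Detection

Suppose that $\lambda_{\min}(\Sigma)\ge1/M$. Adding noise turns $\mathcal G(\Sigma,t)$ into the sequence model $N(\beta,MI/t)$, so upper bounds for sparse normal means carry over by Corollary 2.

For example, let $G$ be a group of $d\ge k$ coordinates. The risk bounds of Collier et al. (2017, 2020) and Chebyshev's inequality show that $\|\beta_G\|_2$ and, when $k>\sqrt d$, $\|\beta_G\|_1$ can be estimated with errors of respective orders
$$\sqrt{\frac{k\log(1+\sqrt d/k)}{n_{\rm eff}}}\qquad\text{and}\qquad\frac{k}{\sqrt{n_{\rm eff}\log(1+k^2/d)}}$$
at any fixed confidence level.

Now let $\Sigma$ be arbitrary, and suppose that $D\ll n$ and $m\gg\min\{D^2,p\}$. By Theorem 1, two hypotheses that can be tested with vanishing error in $\mathcal G(\Sigma,(1-\eta)n)$, for some fixed $\eta>0$, can also be tested with vanishing error from the semi-supervised data. Detection boundaries of the benchmark are therefore attained with their sharp constants.

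### 4.3 Application 3: Explained Variance

The variance explained by a group $G$ of $d$ centred covariates is $Q_G=\beta_G^\top\Sigma_{GG}\beta_G$. It depends on $\Sigma$ as well as on $\beta$, so we use the second part of Theorem 2.

**Corollary 3.** *Suppose that $n\le p$, $d\le m$ and the eigenvalues of $\Sigma$ lie in $[1/M,M]$. Over $k$-sparse vectors with $\|\beta_G\|\le R\le1$, there is an estimator with*
$$\{\mathbb E(\widehat Q_G-Q_G)^2\}^{1/2}\lesssim\frac{R}{\sqrt{n_{\rm eff}}}+\frac{\sqrt d}{n_{\rm eff}}.$$

Above the threshold, the second term is of order $\sqrt d/n$. It takes the place of the term $k\log p/n$ in the bound of Cai and Guo (2020) for the total explained variance.

## 5. Discussions

The procedures in this paper come from a minimax theorem. They establish what is statistically possible, and we make no claim that they can be computed efficiently. They use an upper bound on the noise level, and the benchmark is evaluated at that bound. We also do not claim equivalence in Le Cam's distance, since the constant in Theorem 1 grows with the multiplicity.

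Two ranges remain open. When $k=p^{1/2-o(1)}$ and $k\ll\sqrt p$, our necessary and sufficient conditions on $m$ can differ by logarithmic factors. When $k\gg\sqrt p$ and $m\ll p$, a loss relative to the benchmark is unavoidable, but we have not shown that (3) gives its exact order.

## Appendix A. Proof

We treat bounded losses (*Case I*) and quadratic loss (*Case II*) together. Set $A=1$ in Case I and $K=1$ in Case II. In Sections A.1–A.3 and Appendix B,
$$\delta=\eta/20,\qquad q=(1+\log K)/\delta,\qquad \varepsilon_0=\delta e^{-AD}.$$
Since $D\ge\log(ep)$, we have $\varepsilon_0\le\delta p^{-A}$. Numbered constants depend only on $\eta,K,A,M$. The constant $C$ in each theorem is chosen last and is sufficiently large. The lemmas are proved in Appendix B.

### A.1 Preliminaries

**Reduction to finite priors.** In a dominated model, randomized rules with total mass at most one on $\mathcal A$ form a convex, weak\* compact set. Missing mass can be given to any action without lowering the reward. Each expected reward is affine and continuous, because $\sum_au(a,\beta)\le K$. Estimators with values in the unit ball also form a convex, weak\* compact set, on which each quadratic risk is convex and lower semicontinuous. By the minimax theorem of Fan (1953), for every bounded function $b$ of the parameter,
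$$\min_{\rm rule}\ \sup_{\rm parameter}(\text{risk}-b)=\sup_\pi\ \min_{\rm rule}\int(\text{risk}-b)\,d\pi, \tag{6}$$
where $\pi$ ranges over finitely supported priors and "risk" means expected loss.

**A smooth potential.** Let $\Omega$ be a finite set whose elements $\omega$ carry vectors $\beta_\omega\in\Theta$. Write $u_a=u(a,\beta_\omega)$ and $\nu(f)=\int f\,d\nu$. For a nonnegative measure $\nu$ on $\Omega$, define
$$\Psi(\nu)=\Big\{\sum_a\nu(u_a)^q\Big\}^{1/q}\ \ \text{(Case I)},\qquad \Psi(\nu)=\frac{\|\nu(T)\|^2}{\nu(1)}\ \ \text{(Case II)}.$$
Both functions are convex and positively homogeneous. Both are 3-Lipschitz for the $\ell_1$ norm on measures. In Case I this follows from $(\sum_au_a^q)^{1/q}\le K^{1/q}\le2$, and in Case II by differentiation.

From now on $\nu$ is a probability, so $0\le\Psi(\nu)\le2$. In Case I let $U=\max_a\nu(u_a)$ be the Bayes reward. Then
$$U\le\Psi(\nu)\le K^{1/q}U^{1-1/q}\le e^\delta(U+1/q)\le U+4\delta. \tag{7}$$
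In Case II the Bayes risk is $V(\nu)=\nu(\|T\|^2)-\Psi(\nu)$.

We attach to $\nu$ a family of signed measures $\zeta_a$ of total mass zero. In Case II, $\zeta_a=(T_a-\nu(T_a))\nu$ for the coordinates $T_a$ of $T$. In Case I, for the actions with $\nu(u_a)>0$, put
$$w_a=\frac{\nu(u_a)^q}{\Psi(\nu)^q},\quad \nu_a=\frac{u_a\nu}{\nu(u_a)},\quad\bar\nu=\sum_aw_a\nu_a,\quad \zeta_a=\sqrt{\frac{(q-1)\Psi(\nu)w_a}2}\,(\nu_a-\bar\nu).$$
If there are no such actions, the family is empty and the lemmas below are trivial. Otherwise $\Psi(f\nu)=\Psi(\nu)\{\sum_aw_a\nu_a(f)^q\}^{1/q}$ for $f\ge0$. In both cases, as $f\to0$,
$$\Psi((1+f)\nu)=\Psi(\nu)+(\text{a linear function of }f)+\sum_a\zeta_a(f)^2+o(\|f\|^2). \tag{8}$$
For a given $\Sigma$, define
$$\Gamma(\nu)=\sum_a|\zeta_a(\beta)|_\Sigma^2,\qquad\Lambda(\nu)=\sum_a\|\zeta_a\|_1^2 .$$
Then $\Lambda(\nu)\le4q$ in both cases, and $\Lambda(\nu)\le V(\nu)$ in Case II.

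**Gains.** An observation with densities $f=(f_\omega)$ raises the expected potential of the posterior by
$${\rm gain}(\nu;f)=\int\Psi(f\nu)-\Psi(\nu),$$
which is nonnegative by Jensen's inequality.

Realize $\mathcal G(\Sigma,s)$ as $Y_s=s\beta+\Sigma^{-1/2}\mathbb B_s$ with a Brownian motion $\mathbb B$, and let $\nu_s$ be the posterior given $Y_s$. Let $Z_s(\omega)$ be the likelihood ratio against $\beta=0$. By homogeneity, $\mathbb E\Psi(\nu_s)=\mathbb E_0\Psi(Z_s\nu)$. Under $\beta=0$ we have $dZ_s(\omega)=Z_s(\omega)\beta_\omega^\top\Sigma^{1/2}d\mathbb B_s$. Itô's formula and (8) give
$$\frac d{ds}\mathbb E\Psi(\nu_s)=\mathbb E\Gamma(\nu_s). \tag{9}$$
Since $\Omega$ is finite, $\Gamma$ is bounded. This justifies the termwise differentiation of the Poisson mixtures below.

**A Gaussian identity.** Let $f_v$ be the density of $N(0,I+gv^\top+vg^\top)$ with respect to $P_0=N(0,I)$, where $v\perp g$ and $\|g\|\|v\|<1$. For covariances $I+E$ and $I+E'$ of this form, the integral of the product of the likelihood ratios is $\det(I-EE')^{-1/2}$. Hence
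$$\int f_vf_{v'}\,dP_0=(1-\|g\|^2v^\top v')^{-1}. \tag{10}$$

### A.2 Proof of Theorems 1 and 2

Let $\|\cdot\|_*$ be the norm whose unit ball is the convex hull of the $2k$-sparse vectors $\theta$ with $|\theta|_\Sigma\le1$. Thus $\|\theta\|_*\le|\theta|_\Sigma$ for $2k$-sparse $\theta$.

With the constants $\gamma_0$ and $C_0$ of Lemma 1, put $\kappa_l=C_0D/l$ if $l<C_0p$, and $\kappa_l=0$ otherwise. Call a family $z_1,\dots,z_l$ *$\Sigma$-regular* if
$$\frac1l\sum_{i\in S}(z_i^\top v)^2\ge(1-\delta)|v|_\Sigma^2-\kappa_l\|v\|_*^2 \tag{11}$$
for all $v\in\mathbb R^p$ and all index sets $S$ with $|S|\ge(1-\gamma_0)l$.

**Lemma 1.** *There are constants $\gamma_0>0$ and $C_0$ such that, under (A1), $l$ independent copies of $X$ are $\Sigma$-regular with probability at least $1-e^{-l/C_0}$.*

Let $n_0=\lceil\delta n\rceil$, and let $\widehat\beta$ be a least squares estimator over all $k$-sparse vectors, computed from the first $n_0$ labelled observations.

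**Lemma 2.** *There is a constant $C_1$ such that, with probability at least $1-\varepsilon_0$,*
$$\frac1{m-n_0}\sum_{i>n_0}\{X_i^\top(\beta-\widehat\beta)\}^2\le\frac{C_1D}n. \tag{12}$$

The next lemma compares one label with one unit of benchmark precision. Each $\omega$ now also carries conditional error laws satisfying (A2). We write $\theta_\omega=\beta_\omega-\widehat\beta$ and regard $\widehat\beta$ as fixed.

**Lemma 3.** *There is a constant $\rho_0>0$ with the following property. Let $z_1,\dots,z_l$ be $\Sigma$-regular and let $\rho\le\rho_0$. Suppose that $|\theta_\omega|_\Sigma\le\rho$ and $l^{-1}\sum_i(z_i^\top\theta_\omega)^2\le\rho^2$ on the support of $\nu$. Then observing a uniformly chosen index $i$, together with a response at $z_i$, has gain at least*
$$(1-10\delta)\Gamma(\nu)-\kappa_l\rho^2\Lambda(\nu).$$

By (6), it suffices to bound the Bayes risk for a prior on a finite set $\Omega$ of pairs $\omega=(\beta,P)$. Put $t=n_{\rm eff}$, $\lambda=1-10\delta$ and $n_1=n-2n_0$.

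*Step 1: conditioning on the pool.* Let $z_1,\dots,z_{m-n_0}$ be a uniformly random rearrangement of $X_{n_0+1},\dots,X_m$. Let $I_j$ be the position of $X_{n_0+j}$ in this list. Write $W$ for the list together with the first $n_0$ labelled observations. Both $\widehat\beta$ and $\widehat\Sigma$ are functions of $W$.

The covariates are i.i.d., so the permutation is independent of $(\omega,W)$. Given $(\omega,W)$, the observations $\xi_j=(I_j,y_{n_0+j})$ therefore arise by sampling the list without replacement and drawing an independent response at each sampled point. For $j\le n_1$, the set $S_j$ of positions left after $j$ draws has at least $N+n_0\ge\delta m$ elements.

Let $\Omega_W$ be the set of $\omega$ for which $\beta_\omega$ satisfies (12). Let $\nu_W$ be the law of $\omega$ given $W$ and $\omega\in\Omega_W$. In Steps 2 and 3 we fix $W$ and use $\nu_W$ as the prior. We also fix an arbitrary nonsingular $\Sigma$, *which need not be the covariance that generated the pool*.

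*Step 2: one label.* Let $j_*$ be the first $j\ge0$ such that $j=n_1$ or $(z_i)_{i\in S_j}$ is not $\Sigma$-regular. Define the information $\mathcal F_j$, for all $j\ge0$, to consist of $\xi_1,\dots,\xi_{\min(j,j_*)}$ and, if $j\ge j_*$, of $\omega$ itself. Let $Y_s$ be generated with an independent Brownian motion. Write $\nu_{j,s}$ for the posterior given $\mathcal F_j$ and $Y_s$, and put $F_j(s)=\mathbb E\Psi(\nu_{j,s})$. By (9), $F_j'(s)=\mathbb E\Gamma(\nu_{j,s})$.

Suppose that $j<j_*$. Regularity of the full list and (12) give $|\theta_\omega|_\Sigma^2\le2C_1D/n$ on $\Omega_W$, because $\kappa_{m-n_0}\le1/4$. The average of $(z_i^\top\theta_\omega)^2$ over $S_j$ is at most $C_1D/(\delta n)$. So Lemma 3 applies to $S_j$ with $\rho^2=C_1D/(\delta n)$, which is at most $\rho_0^2$ when $n\ge CD$. Revealing $\omega$ at the next step can only increase the gain.

If $j\ge j_*$, the posterior is a point mass and $\Gamma=0$. Taking expectations over the two cases gives
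$$F_{j+1}(s)-F_j(s)\ge\lambda F_j'(s)-\varepsilon\,\mathbb E\Lambda(\nu_{j,s})\qquad(j\ge0,\ s\ge0). \tag{13}$$
Here $\varepsilon=C_0C_1D^2/(\delta^2nm)$, and we may take $\varepsilon=0$ if $\delta m\ge C_0p$. By (3), $\varepsilon t/\lambda\le\delta/(4q)$ for large $C$.

*Step 3: interpolation.* Let $(J_x)$ be an independent Poisson process of rate one. For $0\le x\le x_*=t/\lambda$, put $H(x)=\mathbb EF_{J_x}(t-\lambda x)$. As $x$ increases, benchmark precision is exchanged for labels. By (13),
$$H'(x)=\mathbb E\big[(F_{J_x+1}-F_{J_x}-\lambda F'_{J_x})(t-\lambda x)\big]\ge-\varepsilon\,\mathbb E\Lambda(\nu_{J_x,t-\lambda x}).$$
In Case I, the bound $\Lambda\le4q$ gives $H(x_*)\ge H(0)-\delta$. In Case II, the bound $\Lambda\le V$ and Gronwall's inequality give
$$\nu_W(\|T\|^2)-H(x_*)\le e^\delta\{\nu_W(\|T\|^2)-H(0)\}.$$

The value $H(0)$ is at least the expected potential in $\mathcal G(\Sigma,t)$. The value $H(x_*)$ is the expected potential given $\mathcal F_J$, where $J=J_{x_*}$. On the event $J<j_*$, the Bayes rule given $\mathcal F_J$ is a function of $J$ and the actual data. Off this event use a fixed action, or the estimate $0$, at a loss of at most one.

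Let $\alpha(\Sigma,W)=\mathbb P(J\ge j_*\mid W)$, and let $B(W)$ be the Bayes risk of the actual data under $\nu_W$. A Bayes risk in the benchmark is at most the minimax risk. Using also (7), we obtain
$$B(W)\le\begin{cases}\nu_W(c)+\mathcal R(\Sigma,t)+5\delta+\alpha(\Sigma,W)&\text{in Case I},\\ e^\delta\mathcal Q(T;\Sigma,t)+\alpha(\Sigma,W)&\text{in Case II}.\end{cases} \tag{14}$$

*Step 4: adaptation to $\Sigma$.* The left side of (14) does not depend on $\Sigma$. We may therefore put $\Sigma=\Sigma_\omega$ and average the right side over $\omega\sim\nu_W$.

Under any $\omega$, the points indexed by $S_j$ are $X_{n_0+j+1},\dots,X_m$, an i.i.d. sample. Also $x_*\le(1-\delta)n_1$, since $t\le(1-20\delta)n$ and $n_1\ge(1-4\delta)n$. Lemma 1 and the Poisson tail bound give
$$\mathbb E_\omega\,\alpha(\Sigma_\omega,W)\le ne^{-\delta m/C_0}+e^{-\delta^2n_1/2}\le\varepsilon_0 .$$
By Lemma 2, $\mathbb P(\omega\notin\Omega_W)\le\varepsilon_0$.

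Use the Bayes rule for $\nu_W$ and integrate over $W$. In Case I, $c(\beta)+\mathcal R(\Sigma,t)\ge0$ for all $\beta$ and $\Sigma$, so
$$\mathbb E\big[1-u(\hat a,\beta)-c(\beta)-\mathcal R(\Sigma_\omega,t)\big]\le5\delta+2\varepsilon_0\le\eta .$$
In Case II the loss never exceeds $4$, so
$$\mathbb E\big[\|\widehat T-T\|^2-(1+\eta)\mathcal Q(T;\Sigma_\omega,t)\big]\le5\varepsilon_0\le p^{-A}.$$
Now (6) proves (4) and (5).

Finally, $\widehat\Sigma$ is fixed in Steps 2 and 3. For a target $T(\beta,\widehat\Sigma)$, (14) thus holds with $\min\{g(\Sigma,\widehat\Sigma),1\}$ in place of $\mathcal Q$, and Step 4 is unchanged. ∎

### A.3 Proof of Theorem 3

For densities $f_\omega$ with respect to a probability $P_0$, put $\mathcal E(f)=\sum_a\int\zeta_a(f)^2\,dP_0$.

**Lemma 4.** *There are constants $\tau>0$ and $C_2$ with the following property. If the $L^2(P_0)$ norm of $(f_\omega-1)\mathbf 1\{|f_\omega-1|>\tau\}$ is at most $e_0\le1$ for every $\omega$, then*
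$$|{\rm gain}(\nu;f)-\mathcal E(f)|\le\delta\,\mathcal E(f)+C_2e_0 .$$

Fix a finitely supported prior on $\Theta$. Draw $Y^0$ from $\mathcal G(\Sigma,\delta n)$, and let $\widetilde\beta$ be the support point nearest to $Y^0$ in $|\cdot|_\Sigma$. Put $\vartheta=\Sigma^{1/2}(\beta-\widetilde\beta)$. The inequality $|Y^0-\widetilde\beta|_\Sigma\le|Y^0-\beta|_\Sigma$ and the maximal inequality (16) below show that $\|\vartheta\|^2\le\rho^2:=C_3D/n$ with probability at least $1-\varepsilon_0$.

Set $\sigma^2=1-\|\vartheta\|^2$ on this event and $\sigma^2=1$ otherwise. This defines a prior on $(\beta,\sigma)$. Give the oracle $Y^0$, and also $\beta$ if $\|\vartheta\|>\rho$. This can only lower its Bayes risk.

Condition on this side information, in the case $\|\vartheta\|\le\rho$. The pair $(\Sigma^{-1/2}X_i,\ y_i-X_i^\top\widetilde\beta)$ has the density $f_\vartheta$ of (10), with $g$ the last coordinate vector. We compare it with the density $f^h_\vartheta$ of $N(\sqrt h\,\vartheta,I)$ relative to $N(0,I)$, where $h=\lceil C_4\log(en)\rceil$. The latter is the benchmark with precision $h$.

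Let $\Gamma_j=\sum_a\|\zeta_a(\vartheta^{\otimes j})\|^2$, so that $\Gamma_1=\Gamma(\nu)$ and $\Gamma_j\le4q\rho^{2j}$. Expand (10) and the identity $\int f^h_\vartheta f^h_{\vartheta'}\,dP_0=e^{h\vartheta^\top\vartheta'}$ in power series. This gives
$$\mathcal E(f)=\sum_{j\ge1}\Gamma_j,\qquad\mathcal E(f^h)=\sum_{j\ge1}\frac{h^j}{j!}\Gamma_j .$$
Since $h^j/j!\ge h^2/2$ for $2\le j\le h$, and $\rho\le1/2$,
$$\mathcal E(f)\le\Gamma(\nu)+2h^{-2}\mathcal E(f^h)+4qe^{-h}.$$

Under $P_0$ there are standard normal variables $g_1,g_2$ such that
$$|\log f_\vartheta|\le2\rho(1+g_1^2+g_2^2),\qquad|\log f^h_\vartheta|\le\sqrt h\,\rho|g_1|+h\rho^2 .$$
By assumption $\rho^2\le C_3/(C\log^2(en))$. Both densities therefore have bounded fourth moments. They leave $[1-\tau,1+\tau]$ with probability below any prescribed negative power of $en$ once $C$ is large. By Hölder's inequality, the quantity $e_0$ in Lemma 4 is also below any such power.

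Put $\varepsilon_1=\delta(en)^{-A-1}$. Choose first $C_4\ge32/\delta$ and then $C$ large. Applying Lemma 4 to both families yields
$${\rm gain}(\nu;f)\le(1+\delta)\Gamma(\nu)+8h^{-2}\,{\rm gain}(\nu;f^h)+\varepsilon_1 .$$

Now let $F_j(s)$ be the expected potential given the side information, $j$ labelled observations and an independent observation from $\mathcal G(\Sigma,s)$. When $\beta$ is revealed, all gains vanish. The last display therefore gives
$$F_{j+1}(s)-F_j(s)\le(1+\delta)F_j'(s)+8h^{-2}\{F_j(s+h)-F_j(s)\}+\varepsilon_1. \tag{15}$$
Take independent unit-rate Poisson processes $J$ and $J'$. Put
$$x_*=(1+\delta)n,\qquad s(x)=(1+\delta)x+hJ'_{8x/h^2},\qquad H(x)=\mathbb EF_{J_x}(s(x_*-x)).$$
By (15), $H'\le\varepsilon_1$ on $[0,x_*]$.

The events $J_{x_*}<n$ and $hJ'_{8x_*/h^2}>\delta n$ have probabilities at most $e^{-\delta^2n/4}$ and $e^{-\delta n/(6h)}$. Both bounds are below $\varepsilon_1$. The function $F_j(s)$ takes values in $[0,2]$ and increases in both arguments. Consequently
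$$F_n(0)\le F_0((1+4\delta)n)+(2n+4)\varepsilon_1\le F_0((1+4\delta)n)+\delta n^{-A}.$$

Together with $Y^0$, the right side uses total precision $(1+5\delta)n\le(1+\eta)n$. Withdrawing the occasional disclosure of $\beta$ raises the Bayes risk by at most $4\varepsilon_0$. In Case I, (7) costs a further $4\delta$. Taking the supremum over priors and applying (6) to the benchmark proves both inequalities. ∎

### A.4 Proof of Theorem 4

Under the null, let $(X,y)\sim N(0,I_{p+1})$. For the alternative, choose an $s$-subset $S$ of $\{2,\dots,p\}$ uniformly, and put $v=s^{-1/2}\mathbf 1_S$. Let $a^2=L/m$ and $b^2=L/n$, with $a,b>0$. Give $(X,y)$ the law $N(0,I+gv^\top+vg^\top)$ with $g=ae_1-be_{p+1}$. Then
$$\Sigma=I+a(e_1v^\top+ve_1^\top),\qquad\beta=\frac{ab\,e_1-bv}{1-a^2},\qquad\sigma^2=1-\frac{b^2}{1-a^2}.$$
As $a,b\le1/2$, these parameters are admissible, and $\beta_1\ge ab=h_0$.

Let $S'$ be an independent copy of $S$, and put $o=|S\cap S'|/s$. By (10), the $\chi^2$ divergence of the mixture from the null satisfies
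$$1+\chi^2=\mathbb E\big[\{1-(a^2+b^2)o\}^{-n}(1-a^2o)^{-N}\big]\le\mathbb Ee^{4Lo}\le\Big\{1+\frac s{p-1}(e^{4L/s}-1)\Big\}^s\le e^\delta .$$
The first inequality uses $(1-x)^{-1}\le e^{2x}$ on $[0,1/2]$. The second compares sampling without and with replacement (Hoeffding, 1963). The total variation distance is thus at most $\frac12\sqrt{e^\delta-1}$, which proves the lower bound.

In the benchmark, $Y_1$ has variance at most $2/t$. Rejecting when $Y_1>h_0/2$ gives the stated error. ∎

### A.5 Proof of Corollaries 1 and 3

In Corollary 1 we have $D\asymp k\log p$. Under (a), apply Theorem 1 with $\eta/2$. Apply Theorem 3 with $\eta/2$ and sample size $\lfloor(1-\eta)n\rfloor$. Since $(1+\eta/2)(1-\eta)\le1-\eta/2$ and $\mathcal R(\Sigma,t)$ is nonincreasing in $t$, statement (b) follows.

Suppose that (a) fails, so that $m=O(D^2)$ along a subsequence. Use Theorem 4 with $\delta=p^{-(1-2\gamma)/2}$. Then $L\asymp D$, and $h_0\sqrt n$ is bounded away from zero. Every semi-supervised test has maximal error at least $1/2-o(1)$. The oracle can simulate unlabelled data, so Theorem 1 bounds its error by $\Phi(-c_1)+\eta$, where $c_1>0$ does not depend on $\eta$. For small $\eta$ this contradicts (b).

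For Corollary 3, take $T(\beta,S)=\min\{\beta_G^\top S_{GG}\beta_G/M,1\}$, $A=2$ and $t=n_{\rm eff}$. In the benchmark, the statistic
$$Y_G^\top S_{GG}Y_G-t^{-1}{\rm tr}\{S_{GG}(\Sigma^{-1})_{GG}\}$$
is unbiased for $\beta_G^\top S_{GG}\beta_G$. Its variance is at most $\|S_{GG}\|_{\rm op}^2(4MR^2/t+2M^2d/t^2)$. Dividing by $M$ and projecting onto $[0,1]$ shows that this expression is a valid choice of $g$.

For $d\le m$ we have $\mathbb E\|\widehat\Sigma_{GG}\|_{\rm op}^2\lesssim1$, by a net argument and Bernstein's inequality (Vershynin, 2018). Also $Q_G\le M$ and $\mathbb E(\beta_G^\top\widehat\Sigma_{GG}\beta_G-Q_G)^2\lesssim R^4/m\le R^2/t$. Since $p^{-2}\le d/t^2$, Theorem 2 completes the proof. ∎

## Appendix B. Proof of Lemmas

The $2k$-sparse vectors lie in a union of at most $\binom pk^2\le e^{2D}$ subspaces, each of dimension at most $2k\le2D$. So does their image $\mathcal V$ under any linear map. Suppose that $\mathbb Ee^{v^\top\xi}\le e^{b^2\|v\|^2/2}$ for all $v$. A $1/2$-net in each subspace and a union bound give
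$$\mathbb P\Big(\sup_{v\in\mathcal V,\ \|v\|\le1}v^\top\xi>7b\sqrt{D+x}\Big)\le e^{-x},\qquad x\ge0. \tag{16}$$

### B.1 Proof of Lemma 1

By homogeneity we may assume $|v|_\Sigma=1$. If $\kappa_l\|v\|_*^2>1$, the right side of (11) is negative. It remains to treat $\mathcal U=\{v:|v|_\Sigma=1,\ \kappa_l\|v\|_*^2\le1\}$.

Let $\psi(x)=\min\{x^2,B^2\}$ with $B^2=8M^4/\delta$. Condition (A1) gives $\mathbb E(v^\top X)^4\le2M^4$, so $\mathbb E\psi(v^\top X)\ge1-\delta/4$. Put
$$Z=\sup_{v\in\mathcal U}\Big\{\mathbb E\psi(v^\top X)-\frac1l\sum_i\psi(v^\top X_i)\Big\}.$$
Let $\bar X$ be the average of the $X_i$ after multiplication by independent random signs. Symmetrization and contraction give $\mathbb EZ\le4B\,\mathbb E\sup_{\mathcal U}v^\top\bar X$.

If $l\ge C_0p$, the last expectation is at most $\sqrt{p/l}\le C_0^{-1/2}$. Otherwise apply (16) to $\sqrt l\,\Sigma^{-1/2}\bar X$. This bounds the expectation by an absolute constant times $\kappa_l^{-1/2}M\sqrt{D/l}=MC_0^{-1/2}$. Thus $\mathbb EZ\le\delta/4$ for large $C_0$.

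By the bounded differences inequality, $Z\le\delta/2$ with probability at least $1-e^{-l\delta^2/(8B^4)}$. Take $\gamma_0=\delta/(4B^2)$. Deleting at most $\gamma_0l$ terms lowers $l^{-1}\sum_i\psi(v^\top X_i)$ by at most $\delta/4$. Since $x^2\ge\psi(x)$, inequality (11) follows. ∎

### B.2 Proof of Lemma 2

Let $\mathbf X$ and $\boldsymbol\epsilon$ be the design matrix and errors of the first $n_0$ observations, and put $\theta=\beta-\widehat\beta$. By the definition of $\widehat\beta$, we have $\|\mathbf X\theta\|^2\le2|\boldsymbol\epsilon^\top\mathbf X\theta|$. Apply (16) conditionally on $\mathbf X$. With probability at least $1-\varepsilon_0/3$, this gives $\|\mathbf X\theta\|^2\le C_5D$.

By Lemma 1, $|\theta|_\Sigma^2\le2\|\mathbf X\theta\|^2/n_0$ with probability at least $1-\varepsilon_0/3$. The remaining covariates are independent of $\theta$. By Bernstein's inequality, the left side of (12) is at most $2|\theta|_\Sigma^2$ with probability at least $1-\varepsilon_0/3$. The last two steps use $n\ge CD$. Take $C_1=4C_5/\delta$. ∎

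### B.3 Proof of Lemma 3

The index is ancillary, so the gain is the average over $i$ of the gain $G_i$ from a response at $z_i$. Fix $i$, and write $\mu_\omega=z_i^\top\theta_\omega$ and $r=y-z_i^\top\widehat\beta=\mu_\omega+\epsilon$.

Let $\tau$ be a small constant with $\tau^2\le\delta$, specified below. Call $i$ *good for $a$* if $(\nu_a+\bar\nu)(\mu^2)\le\tau^2$ in Case I, or if $\nu(\mu^2)\le\tau^2$ in Case II. We claim that
$$G_i\ge(1-9\delta)\sum_{a:\ i\text{ good for }a}\{z_i^\top\zeta_a(\theta)\}^2. \tag{17}$$

The claim implies the lemma. By Markov's inequality, at most $2l\rho^2/\tau^2$ indices are not good for a given $a$. This is at most $\gamma_0l$ if $\rho_0^2=\gamma_0\tau^2/2$. Moreover, $\zeta_a(\theta)=\zeta_a(\beta)$ and $\|\zeta_a(\theta)\|_*\le\rho\|\zeta_a\|_1$. Average (17) over $i$ and apply (11) for each $a$.

*Proof of (17) in Case II.* The Cauchy–Schwarz inequality gives
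$$G_i=\sum_a{\rm Var}\{\mathbb E(T_a\mid r)\}\ge\sum_a\frac{{\rm Cov}(T_a,r)^2}{\mathbb Er^2}\ge\sum_a\frac{\zeta_a(\mu)^2}{1+\nu(\mu^2)}.$$

*Proof of (17) in Case I.* Let $f_a$ and $\bar f=\sum_aw_af_a$ be the densities of $r$ under $\nu_a$ and $\bar\nu$. Write $\langle\cdot\rangle$ for averages over $a$ with weights $w_a$, and put $\varrho_a=f_a/\bar f$. Then
$$G_i=\Psi(\nu)\int\bar f\,\{\langle\varrho^q\rangle^{1/q}-1\}.$$

We first derive a variational bound. Let $\varphi_a(r)$ be any functions bounded by $\delta/2$. Put $g_a=\varphi_a-\langle\varphi\rangle$ and $q'=q/(q-1)$. Since $|g_a|\le\delta$, $\langle g\rangle=0$ and $1<q'\le2$, Taylor's formula gives
$$\langle(1+g)^{q'}\rangle^{1/q'}\le1+b,\qquad b=\frac{\langle\varphi^2\rangle}{2(q-1)(1-\delta)}.$$
Also $\langle\varrho\rangle=1$, so $|\langle\varrho g\rangle|\le\delta$. By Hölder's inequality,
$$\langle\varrho^q\rangle^{1/q}\ge\frac{1+\langle\varrho g\rangle}{1+b}\ge1+\langle(\varrho-1)\varphi\rangle-(1+\delta)b .$$
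Integrating against $\bar f$, we obtain
$$\frac{G_i}{\Psi(\nu)}\ge\sum_aw_a\Big\{\int(f_a-\bar f)\varphi_a-\frac{1+4\delta}{2(q-1)}\int\bar f\varphi_a^2\Big\}. \tag{18}$$

Let $\Delta_a=(\nu_a-\bar\nu)(\mu)=\int r(f_a-\bar f)$. If $i$ is not good for $a$, take $\varphi_a=0$. Otherwise $|\Delta_a|\le2\tau$, and we take $\varphi_a$ to be $(q-1)\Delta_ar$ clipped to $[-\delta/2,\delta/2]$. Clipping occurs only when $|r|>B:=\delta/(4q\tau)$, and
$$|\varphi_a-(q-1)\Delta_ar|\le\frac2\delta(q-1)^2\Delta_a^2\,r^2\mathbf 1\{|r|>B\}.$$
Since $r^2\mathbf 1\{|r|>B\}\le16\epsilon^4/B^2+4\mu^2$ and $\mathbb E\epsilon^4\le2M^4$,
$$\int(f_a+\bar f)\,r^2\mathbf 1\{|r|>B\}\le\frac{64M^4}{B^2}+4\tau^2 .$$
Choose $\tau$ so small that the right side is at most $\delta^2/(2q)$. Then
$$\int(f_a-\bar f)\varphi_a\ge(1-\delta)(q-1)\Delta_a^2,\qquad\int\bar f\varphi_a^2\le(1+\delta)(q-1)^2\Delta_a^2 .$$
The expression in braces in (18) is therefore at least $\frac12(1-9\delta)(q-1)\Delta_a^2$. By the definition of $\zeta_a$, this proves (17). ∎

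### B.4 Proof of Lemma 4

For $g:\Omega\to[0,\infty)$, let $R(g)=\Psi(g\nu)-\ell(g)$, where the linear form $\ell$ is the derivative of $g\mapsto\Psi(g\nu)$ at $g\equiv1$. Homogeneity gives $\ell(1)=\Psi(\nu)$, so ${\rm gain}(\nu;f)=\int R(f)\,dP_0$. The function $R$ is 6-Lipschitz on $L^1(\nu)$.

In Case II, $R(g)=\sum_a\zeta_a(g)^2/\nu(g)$. In Case I,
$$R(g)=\Psi(\nu)\,\bar\nu(g)\big\{\langle(1+\Delta)^q\rangle^{1/q}-1\big\},\qquad\Delta_a=\frac{(\nu_a-\bar\nu)(g)}{\bar\nu(g)},\qquad\langle\Delta\rangle=0 .$$
Suppose that $|g-1|\le\tau\le1/2$, so that $|\Delta_a|\le4\tau$. By Taylor's formula, in both cases $R(g)$ lies within a factor $1\pm\delta$ of $\sum_a\zeta_a(g)^2$ when $q\tau/\delta$ is sufficiently small.

Let $\tilde f$ be $f$ clipped to $[1-\tau,1+\tau]$. Then
$$\Big|\int R(\tilde f)\,dP_0-\mathcal E(\tilde f)\Big|\le\delta\,\mathcal E(\tilde f),\qquad\Big|\int\{R(f)-R(\tilde f)\}\,dP_0\Big|\le6e_0 .$$
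Minkowski's inequality gives $|\mathcal E(f)^{1/2}-\mathcal E(\tilde f)^{1/2}|\le\Lambda(\nu)^{1/2}e_0$. Finally, $\mathcal E(\tilde f)\le\Lambda(\nu)\le4q$, so $|\mathcal E(f)-\mathcal E(\tilde f)|\le12qe_0$. Combining these bounds proves the lemma. ∎
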